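# Dynamic Vertex Connectivity for All Values: Subquadratic and Worst-Case Update Time

Claude

*Autonomous unpublished manuscript*

## Abstract

The vertex connectivity $\kappa$ of an $n$-node directed graph is the smallest number of nodes whose removal destroys strong connectivity. We study how to maintain $\kappa$ under edge insertions and deletions. Sankowski [SODA'07] maintains whether $\kappa\ge k$ in $O(n^{1.575}+nk^2)$ time per update, which is subquadratic only for $k\ll\sqrt n$. For unrestricted $\kappa$, we are not aware of any earlier algorithm that beats recomputing from scratch, even on undirected graphs and with amortization.

*Subquadratic update time for every $\kappa$:* We maintain the exact vertex connectivity, together with a minimum vertex cut, in $O(n^{1.58})$ worst-case update time after $O(n^{2.58})$ preprocessing time. The algorithm works for directed and undirected graphs. It is randomized (Monte Carlo) and correct against an adaptive adversary.

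Our starting point is an idea that van den Brand and Nanongkai [FOCS'19] used for dynamic distances: serve a hitting set with structures that keep only a thin part of a matrix inverse, and run a complete dynamic inverse next to them.

## 1 Introduction

A *vertex cut* of a directed graph $G=(V,E)$ is a partition $(L,S,R)$ of $V$ such that $L$ and $R$ are nonempty and no edge leads from $L$ to $R$. The *vertex connectivity* $\kappa$ is the minimum of $|S|$ over all vertex cuts, or $n-1$ if $G$ is complete. Undirected graphs are the special case where every edge is present in both directions.

On dense graphs, $\kappa$ can be computed in $n^{2+o(1)}$ time [LNP+21, CKL+22, CMT26]. We consider the dynamic version.

**Problem 1.1 (Dynamic vertex connectivity).** Support the following operations.

- Preprocess$(G)$: read an unweighted directed graph on $n$ nodes.
- Update$(u,v)$: insert or delete the edge $(u,v)$, then return $\kappa$ and, unless $G$ is complete, a minimum vertex cut.

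Let $\omega(a,b,c)$ be the exponent of multiplying an $n^a\times n^b$ matrix by an $n^b\times n^c$ matrix, and let $\omega=\omega(1,1,1)$.

**Theorem 1.2 (Main result).** *For $0<\mu<1$, let*
$$\Phi=n^{1+\mu}+n^{1+\omega(1,\mu,\mu)-2\mu}.$$
*Problem 1.1 has a Monte Carlo algorithm with $\tilde O(n\Phi)$ preprocessing time and $\tilde O(\Phi)$ worst-case update time. On any polynomially long update sequence, all answers are correct with high probability, even if updates depend on earlier answers.*

*For $\mu=0.5795$, the preprocessing time is $O(n^{2.58})$ and the update time is $O(n^{1.58})$.*

Any bound $\omega<3$ gives a subquadratic update time. If $\omega=2$, the update exponent becomes $1.5$ (see Appendix B).

### 1.1 Consequences

Theorem 1.2 answers the following question positively.

**Question 1.3 (Beating recomputation).** Can the exact vertex connectivity be maintained in $O(n^{2-\epsilon})$ update time for some constant $\epsilon>0$, with no restriction on its value?

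**Directed graphs.** The closest earlier work is by Sankowski [San07], who maintains whether $\kappa\ge k$ in $O(n^{1.575}+nk^2)$ time. Our bound is smaller once $k$ exceeds $n^{0.29}$, and it does not depend on $k$.

Even for $k=1$, which is strong connectivity, the best bound we know of is about $n^{1.53}$ [San04, BNS19]. That exponent also becomes $1.5$ if $\omega=2$. The connectivity of one fixed pair of nodes can be maintained in $O(n^{1.407})$ time [San07, BNS19], but $\kappa$ is a minimum over all non-adjacent pairs.

**Undirected graphs.** Biconnectivity can be maintained in polylogarithmic amortized time [HLT01]. For a general threshold $k$, one can maintain a sparse certificate [NI92, EGIN97] and run a static algorithm on it. This takes $kn^{1+o(1)}$ time per update, which is faster than our algorithm for $k<n^{0.57}$ but quadratic for $k=\Theta(n)$.

Recent work treats exact vertex connectivity under insertions only [AHKR26]. For undirected *edge* connectivity, sublinear update time is known for all values [KK26].

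**Reporting the cut.** Algebraic data structures usually return only a number. Ours also returns a cut, and with high probability that cut is a function of the current graph alone. This is why an adaptive adversary learns nothing from it, an argument also used in [BN19, KMS22].

**Techniques.** Van den Brand and Nanongkai [BN19] faced a quadratic bottleneck for distances: a hitting set has $n/h$ nodes, and each needs $nh$ coefficients of a polynomial matrix inverse. They maintain only selected coefficients and refresh them by rectangular matrix products. The missing information comes from a few queries to Sankowski's data structure, which runs in parallel.

Vertex connectivity has a bottleneck of the same shape: $n/\ell$ sampled nodes, each with a matching instance of size $n\ell$. We use the same division of work, although our matrices have no polynomial entries. Each sampled node maintains a thin part of an inverse and reads the rest from a complete dynamic inverse.

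The new step is to let many sampled nodes share one complete inverse while the graph changes. For this we make the common-neighborhood clustering of [JNSY25, BJMY25] dynamic, and we encode the graph so that creating a cluster is cheap.

Fast matrix multiplication seems unavoidable for directed graphs. Under the Boolean matrix multiplication conjecture, no combinatorial algorithm maintains even strong connectivity with truly subcubic preprocessing and truly subquadratic time per operation [AW14].

## 2 Technical Overview

Write $N[u]$ for the set consisting of $u$ and its out-neighbors, and let $N[L]=\bigcup_{u\in L}N[u]$. Fix a minimum cut $(L,S,R)$. By also running the algorithm on the reverse graph, we may assume $|L|\le|R|$. By trying all powers of two, we may assume $\ell\le|L|<2\ell$.

### 2.1 Basic Tools

**Hitting sets.** A sample of $\tilde O(n/\ell)$ nodes contains some $x\in L$. If we also know some $y\in R$, then $\kappa$ follows from the size of a maximum matching in one bipartite graph. That size is the rank of a random matrix. We call such an instance a *probe*.

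**Similar neighborhoods.** Every degree is at least $\kappa$, so the neighborhoods of any two nodes of $L$ differ in only $O(\ell)$ elements. Li et al. [LNP+21] use this to shrink each instance to $\tilde O(n\ell)$ edges.

These tools are not enough. Recomputing all probes costs $(n/\ell)\cdot n\ell=n^2$. Giving each probe its own dynamic rank structure costs $n^{2.407}/\ell$, which is too much for small $\ell$.

### 2.2 Proof Sketch of Theorem 1.2

**Sharing one inverse.** We group the nodes into clusters whose neighborhoods lie within Hamming distance $\tilde O(\ell)$ of a center. With constant probability, $L$ lies in one cluster. Each cluster has a matrix with a complete dynamic inverse, which we call its *trunk*.

The matrix of a probe differs from the matrix of its cluster in $\tilde O(\ell)$ entries. An edge update changes only the cluster of the edge's tail.

**Thin copies.** A probe is stored as a *fork* of a trunk. A fork reads the trunk's data without copying it and stores only its own corrections. If it receives at most $t$ updates, each costs $\tilde O(t\Phi/n)$.

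We discard all forks after $O(\ell)$ graph updates, so $t=\tilde O(\ell)$. The $n/\ell$ forks then cost $\tilde O(\Phi)$ per update in total, for every $\ell$.

**Keeping clusters stable.** A node needs about $\ell$ updates to move a distance of $\ell$. We therefore reassign only one node per $\Theta(\ell)$ updates, which changes $\tilde O(\ell)$ matrix entries.

**Recovering the cut.** The cut is given by the support of a kernel vector, which is part of one row of the fork's inverse. Computing that row may take $n\ell$ time. However, the part we need has only $O(\ell)$ nonzero entries. So the fork maintains $\tilde O(\ell)$ selected columns that hold a linear sketch of it.

## 3 Preliminaries

**Complexity measures.** The notation $\tilde O$ hides $\operatorname{polylog} n$ factors. "With high probability" (w.h.p.) means with probability $1-n^{-c}$ for any chosen constant $c$. We work over a prime field $\mathbb F$ of sufficiently large polynomial size, so field operations take $\tilde O(1)$ time. By the Schwartz–Zippel lemma, a nonzero polynomial of degree $O(n)$ is then nonzero at a random point w.h.p.

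**Matrix multiplication.** Let $f=\lceil n^\mu\rceil$, and let $\mathrm{MM}(a,b,c)$ be the cost of an $a\times b$ by $b\times c$ product. As usual, we suppress the arbitrarily small constant in the definition of the exponents, which are symmetric in their arguments. Splitting matrices into blocks gives
$$\mathrm{MM}(n,f,f)=O(f^2\Phi/n),\qquad \mathrm{MM}(n,f,n)=O(f\Phi),\qquad n^\omega=O(n\Phi).\tag{1}$$
For $d\le n$, a $d\times d$ matrix can be inverted in $O(d^\omega)$ operations, and the rank of a $d\times n$ matrix can be found in $O(nd^{\omega-1})$ operations [IMH82].

**Kernels.** The *kernel* of a square matrix $B$ always means $\{z:zB=0\}$, and its dimension is the *nullity*. For $W\subseteq V$, let $\operatorname{diag}(W)$ be the diagonal 0/1 matrix with ones on $W$.

**Cuts.** An edge counter detects complete graphs, so we assume that a vertex cut exists. A *side* is a nonempty set $L$ with $N[L]\ne V$. Its *value* is $|N[L]|-|L|$, and it defines the cut $(L,\,N[L]\setminus L,\,V\setminus N[L])$. Every minimum cut has this form, so $\kappa$ is the least value of a side. We write $\triangle$ for symmetric difference.

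**Lemma 3.1.** *Let $(L,S,R)$ be a minimum cut.*

1. *For $u\in L$, we have $|N[L]\setminus N[u]|<|L|$.*
2. *For every node $v$, both $V\setminus N[v]$ and $\{u:v\notin N[u]\}$ have fewer than $|L|+|R|$ elements.*

*Proof.* All in-degrees and out-degrees are at least $\kappa$. Now use $|N[L]|=\kappa+|L|$ and $n=\kappa+|L|+|R|$. ∎

## 4 Algebraic Dynamic Nullity with Forks

This section proves our algebraic tool. Let $B$ be a square matrix of dimension $O(n)$ that stays nonzero, with a fixed set of *marked* row indices. Let $\operatorname{supp}(B)$ be the set of marked indices at which some kernel vector of $B$ is nonzero.

**Theorem 4.1.** *Fix $1\le s=O(n)$ and a matrix $B_0$. There is a randomized data structure with the following worst-case bounds.*

1. *(Initialization.) Suppose that matrices $B_1,B_2,\dots$ of known nullities differ from $B_0$ in $d_1,d_2,\ldots\ge1$ rows, with $\sum_i d_i=O(n)$. Trunks for all of them can be built in $\tilde O(n\Phi)$ time. Afterwards, a new trunk for $B_0$ takes $O(1)$ time.*
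2. *(Trunks.) Changing one entry of a trunk's matrix takes $\tilde O(\Phi)$ time.*
3. *(Forks.) For $t\ge s$, a private copy of a trunk can be created in $\tilde O(f)$ time. It supports up to $t$ entry changes, each in $\tilde O(t\Phi/n)$ time. In the same time, it reports the nullity of its matrix $B$, and either $\operatorname{supp}(B)$ or "dense". It reports "dense" only if $|\operatorname{supp}(B)|>s$.*

*For any fixed sequence of polynomially many operations, all answers are correct w.h.p.*

We first prove the corresponding statements for matrix inverses and then reduce nullity to them.

### 4.1 Trunks and Forks of an Inverse

Let $K$ have dimension $\tilde O(n)$ and remain invertible. Adding $\alpha\neq0$ to entry $(a,b)$ preserves invertibility if and only if $1+\alpha(K^{-1})_{b,a}\ne0$. One entry query therefore tests whether an update is allowed.

The first lemma is the data structure of [San04], arranged so that it never overwrites finished data.

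**Lemma 4.2.** *We can maintain $K^{-1}=Q_0-U\hat U$, where $Q_0$ is explicit and $U$ has $O(f)$ columns, in $\tilde O(\Phi)$ worst-case time per entry update. Once stored, the matrix $Q_0$, the columns of $U$ and the rows of $\hat U$ are never modified.*

*Proof.* By the Sherman–Morrison formula, an update appends the column $K^{-1}e_a$ to $U$ and the row
$$\frac{\alpha\, e_b^\top K^{-1}}{1+\alpha(K^{-1})_{b,a}}$$
to $\hat U$. Both take $\tilde O(nf)$ time to compute.

Whenever $U$ has at least $f$ columns and no background job is running, start computing the current $Q_0-U\hat U$ in fresh memory. By (1), this costs $\tilde O(f\Phi)$, which we spread over the next $f$ updates. The result then replaces $Q_0$, and the absorbed vectors are removed from the lists. ∎

**Lemma 4.3.** *Given the structure of Lemma 4.2, an integer $t$, and a set $J$ of at most $t$ columns, we can create a private copy in $\tilde O(f)$ time. It supports up to $t$ entry updates, queries for an entry of the inverse, and queries for a row of the inverse restricted to $J$. Each operation takes $\tilde O(t\Phi/n)$ worst-case time.*

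*Proof.* We describe what is stored and then each operation.

**Representation.** Copy the pointers to $Q_0$ and to the vectors of $U$ and $\hat U$. Each update of the copy is either *absorbed* or *pending*. The inverse after the absorbed updates is
$$Q=Q_0-U\hat U-U'\hat U',$$
where $U'$ has one column per absorbed update. We also store the selected columns $\Lambda=(U'\hat U')_{*,J}$. Until the first absorption, $U'$ is empty and $\Lambda=0$ is not stored. An entry of $Q$ takes $O(f+t)$ operations to compute.

There are $k\le\min\{t,2f\}$ pending updates, and the $i$th adds $\alpha_i$ to entry $(a_i,b_i)$. Define the $k\times k$ matrix $\Gamma$ by
$$\Gamma_{ij}=[i=j]/\alpha_i+Q_{b_i,a_j}.$$
By the Woodbury identity, $\Gamma$ is invertible and the current inverse is
$$Q-Q_{*,\vec a}\;\Gamma^{-1}\,Q_{\vec b,*}.\tag{2}$$
We store $\Gamma^{-1}$.

**Update.** The matrix $\Gamma$ gains one row and one column. Computing them takes $O((k+1)(f+t))=O(tf)$ operations. The block inversion formula then updates $\Gamma^{-1}$ in $O((k+1)^2)=O(tf)$ operations.

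**Query.** By (2), row $b$ of the current inverse equals $\gamma Q$, where
$$\gamma=e_b^\top-\sum_{i=1}^k\bigl(Q_{b,\vec a}\,\Gamma^{-1}\bigr)_i\,e_{b_i}^\top .$$
This vector has at most $k+1$ nonzero entries. Computing it, and any one entry of $\gamma Q$, takes $O(tf)$ operations. So does computing
$$(\gamma Q)_J=\gamma\,(Q_0)_{*,J}-(\gamma U)\,\hat U_{*,J}-\gamma\Lambda .$$

**Reset.** When $f$ updates are pending and no job is running, copy $\Gamma^{-1}$ and start a job that absorbs these updates. This happens only if $t\ge f$. The job computes

- the $f$ new columns $Q_{*,\vec a}$ of $U'$;
- the $f$ new rows $\Gamma^{-1}Q_{\vec b,*}$ of $\hat U'$; and
- the new matrix $\Lambda$.

Each product involved has dimensions $\tilde O(n)$, $O(t)$ and $f$ in some order. By (1), the job costs
$$\tilde O\bigl((t/f)\,\mathrm{MM}(n,f,f)\bigr)=\tilde O(tf\Phi/n).$$
We spread it over the next $f$ updates.

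When it finishes, $\Gamma$ consists of four $f\times f$ blocks. Substituting the new $Q$ into the definition of $\Gamma$ shows that the remaining $f$ updates have the matrix $\Gamma_{22}-\Gamma_{21}\Gamma_{11}^{-1}\Gamma_{12}$. Its inverse is the lower right block of $\Gamma^{-1}$, which we already have. The next job starts immediately.

Since $f=O(\Phi/n)$, every operation takes $\tilde O(t\Phi/n)$ time. ∎

### 4.2 From Inverse to Nullity (Proof of Theorem 4.1)

We need a standard sparse recovery sketch (see, e.g., [CF14]).

**Lemma 4.4 (Proven in Appendix A).** *There is a random matrix $P$ with $O(s\log n)$ columns such that, for any fixed vector $z$ of dimension $O(n)$, the following holds w.h.p. From $zP$, in $\tilde O(s)$ time, we either find all marked indices where $z$ is nonzero or correctly report that there are more than $s$.*

*Proof of Theorem 4.1.* We add this sketch to Sankowski's reduction from rank to inverse [San07]. Let $X$ and $Y$ be uniformly random matrices of the same size as $B$. Let $I_k$ be diagonal, with $k$ ones followed by zeros. We maintain the inverse of
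$$K=\begin{pmatrix}B&X&0&-P\\ Y&0&I&0\\ 0&I&I_k&0\\ 0&0&0&I\end{pmatrix}.$$
All trunks share $X$, $Y$ and $P$. Note that
$$(z,g,h,w)\,K=(zB+gY,\;\; zX+h,\;\; g+hI_k,\;\; w-zP).\tag{3}$$

**Nullity.** By (3), $K$ is invertible if and only if $B+XI_kY$ is. This fails when $k$ is less than the nullity of $B$. Otherwise some matrix of rank at most $k$ completes $B$ to an invertible matrix. Then $\det(B+XI_kY)$ is a nonzero polynomial in $X,Y$, and it is nonzero w.h.p.

We keep $k$ equal to the nullity, which an entry change alters by at most one. To change an entry, increase $k$ by one, apply the change, and decrease $k$ at most twice, as long as $K$ stays invertible. This takes $O(1)$ updates and queries. Lemma 4.2, and Lemma 4.3 with parameter $\tilde O(t)$, give the update bounds.

**Support.** If $k=0$, the support is empty, so assume $k\ge1$. The map $z\mapsto zXI_k$ is injective on the kernel of $B$, because $B+XI_kY$ is invertible. The kernel has dimension $k$, so it contains a unique $z$ with $zXI_k=-e_1^\top$. By (3),
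$$(z,\,0,\,-zX,\,zP)\,K=(0,\,0,\,e_1^\top,\,0).$$
Thus $zP$ is one fixed row of $K^{-1}$, restricted to the last block of columns. We choose this block as $J$ in Lemma 4.3.

Let $i\in\operatorname{supp}(B)$, so that coordinate $i$ is a nonzero linear form on the kernel. W.h.p., it is linearly independent, on the kernel, together with the $k-1$ random forms given by columns $2,\dots,k$ of $X$. These random forms vanish on $z\ne0$, so $z_i\ne0$. Hence the marked nonzero positions of $z$ are exactly $\operatorname{supp}(B)$. As $z$ does not depend on $P$, Lemma 4.4 applies.

**Initialization.** Let $K_i$ be the matrix belonging to $B_i$. Compute $Q_0=K_0^{-1}$. A new trunk for $B_0$ only needs a pointer to $Q_0$.

The nullities of $B_i$ and $B_0$ differ by at most $d_i$. So $K_i=K_0+E_i\Delta_i$, where $E_i$ consists of at most $2d_i$ unit columns, and
$$K_i^{-1}=Q_0-(Q_0E_i)\,(I+\Delta_iQ_0E_i)^{-1}\,\Delta_iQ_0 .$$
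All products $\Delta_iQ_0$ together cost $\tilde O(n^\omega)$. If $d_i\le f$, we keep the correction as two thin factors, at cost $\tilde O(nd_i^2)$. Otherwise we multiply it out, at cost $\tilde O(d_i^\omega+(d_i/f)\,\mathrm{MM}(n,f,n))$. Both costs are $\tilde O(d_i\Phi)$ by (1), so the total is $\tilde O(n\Phi)$. ∎

## 5 Results for Vertex Connectivity

We obtain Theorem 1.2 from the following result for one scale $\ell$. Call a side *minimal* if it has value $\kappa$ and no proper subset of it is a side of value $\kappa$.

**Theorem 5.1 (One scale).** *Let $\ell\le n$ be a power of two. After $\tilde O(n\Phi)$ preprocessing time, we can handle $n$ edge updates in $\tilde O(\Phi)$ worst-case time each. After each update, the algorithm lists some sets $L'$, each with its value, a node $x\in L'$, and the set $N[L']\setminus N[x]$. For any fixed update sequence:*

1. *W.h.p., every listed set is a side and its data are correct.*
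2. *Fix a time and a minimum cut $(L,S,R)$ at that time, where $L$ is minimal, $|L|\le|R|$ and $\ell\le|L|<2\ell$. Then $L$ is listed with probability at least $1/15$.*

*Proof of Theorem 1.2.* Run $\Theta(\log n)$ independent copies of Theorem 5.1 for every $\ell$, on both $G$ and its reverse. Order the sides of the two graphs by value, then by size, then by the graph they belong to, and finally lexicographically. Return the cut of the first listed side in this order. Writing it down takes $O(n)$ time.

Let $L$ be the first among *all* sides, and let $(L,S,R)$ be its cut. Then $L$ is minimal. Also $|L|\le|R|$, because $R$ is a side of value $\kappa$ in the other graph. So for a fixed update sequence, w.h.p. $L$ is listed and returned at every time.

To handle more than $n$ updates, we rebuild every $\Theta(n)$ updates. The usual two staggered copies make this worst-case [BN19, Appendix A], at an extra cost of $\tilde O(\Phi)$ per update.

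Finally, consider an adaptive adversary and fix its random bits. Against an ideal algorithm that always returns the first side, it produces one fixed update sequence. W.h.p. our algorithm gives the ideal answers on this entire sequence. In that event, the real interaction is identical to the ideal one. The numerical bounds are in Appendix B. ∎

It remains to prove Theorem 5.1.

### 5.1 Probes

A *probe* is a triple $(C,x,y)$ with $x\in C\subseteq V$ and $y\in V$. It is *valid* if $y\notin N[x]$. Let
$$W=\{u\in C: y\notin N[u]\}.$$
Choose independent uniform $a_{uv},a'_{uv}\in\mathbb F$ once, for all $u,v\in V$. Define the $n\times n$ matrix $T$ by $T_{uv}=a_{uv}$ if $u\in W$ and $v\in N[u]\setminus N[x]$, and $T_{uv}=0$ otherwise. Define $T'$ in the same way from the $a'_{uv}$.

**Lemma 5.2.** *For a valid probe, let $L_0$ be the set of $u\in W$ at which some kernel vector of $T$ is nonzero. W.h.p.:*

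1. *$L_0$ is a side, it contains $x$, and its value is $|N[x]|-|W|+\operatorname{rank}T$.*
2. *The positions at which $\zeta T'$ is nonzero for some kernel vector $\zeta$ of $T$ are exactly $N[L_0]\setminus N[x]$.*
3. *If $L$ is a minimal side with $x\in L\subseteq C$ and $y\notin N[L]$, then $L_0=L$.*

*Proof.* Consider the bipartite graph that joins each $u\in W$ to $N[u]\setminus N[x]$. For $W'\subseteq W$, let $\nu(W')$ be its maximum matching size when restricted to $W'$. By the Schwartz–Zippel lemma, w.h.p. the rows $W'$ of $T$ have rank $\nu(W')$, both for $W'=W$ and for all $W'=W\setminus\{u\}$.

Define $\delta(A)=|A|-|N[A]\setminus N[x]|$. The deficiency form of Hall's theorem says that
$$\max_{A\subseteq W'}\delta(A)=|W'|-\nu(W').$$
Now $u\in L_0$ exactly when row $u$ lies in the span of the other rows, that is, when $\nu(W\setminus\{u\})=\nu(W)$. By the formula, this holds exactly when every maximizer of $\delta$ over subsets of $W$ contains $u$. Since $\delta$ is supermodular, its maximizers are closed under intersection. Thus $L_0$ is the smallest maximizer.

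The node $x$ belongs to $W$ and its row is zero, so $x\in L_0$. Also $y\notin N[L_0]$. Hence $L_0$ is a side of value $|N[x]|-\delta(L_0)$, which proves (1).

For (2), $\zeta T'$ vanishes outside $N[L_0]\setminus N[x]$. Conversely, let $v\in N[u]\setminus N[x]$ with $u\in L_0$, and fix a kernel vector with $\zeta_u\ne0$. Then $(\zeta T')_v$ is a nonzero linear form in the independent values $a'$, so it is nonzero w.h.p.

For (3), we have $L\subseteq W$, and $L$ has value $|N[x]|-\delta(L)=\kappa$. The value of $L_0$ is at least $\kappa$, so $L$ is also a maximizer. Therefore $L_0\subseteq L$ and $L_0$ has value $\kappa$. Minimality gives $L_0=L$. ∎

**Encoding a probe relative to a center.** Fix a set $D\subseteq V$, called the *center*. Define
$$(A_1)_{uv}=\begin{cases}0&\text{if } u\in C,\ v\in D\setminus N[u],\\ a_{uv}&\text{otherwise,}\end{cases}\qquad (A_2)_{uv}=\begin{cases}a_{uv}&\text{if } u\in C,\ v\in N[u]\setminus D,\\ 0&\text{otherwise.}\end{cases}$$
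Define $A_1',A_2'$ in the same way from the $a'_{uv}$. We use three diagonal matrices as switches:
$$Z_0=\operatorname{diag}(W),\qquad Z_1=\operatorname{diag}(D\setminus N[x]),\qquad Z_2=I-\operatorname{diag}(N[x]\setminus D).$$
Checking the columns inside and outside $D$ separately gives
$$T=Z_0(A_1Z_1+A_2Z_2),\qquad T'=Z_0(A_1'Z_1+A_2'Z_2).$$

We embed these formulas in one matrix, as in [Bra21]. Let $B$ be the $7n\times7n$ matrix of the following homogeneous system in seven row vectors, with one row per scalar unknown:
$$\begin{gathered}z=\zeta Z_0,\qquad g_1=zA_1,\qquad g_2=zA_2,\qquad g_1'=zA_1',\qquad g_2'=zA_2',\\ 0=g_1Z_1+g_2Z_2,\qquad w=g_1'Z_1+g_2'Z_2.\end{gathered}$$
Its solutions correspond bijectively to the kernel vectors $\zeta$ of $T$, and they satisfy $w=\zeta T'$. So $B$ has nullity $n-\operatorname{rank}T$.

Mark the coordinates of $z$ and $w$. For a valid probe, Lemma 5.2 shows that $\operatorname{supp}(B)$ consists of $L_0$ in the $z$-block and $N[L_0]\setminus N[x]$ in the $w$-block.

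We call the switches $Z_1=0$, $Z_2=I$ *neutral*. The following properties are immediate from the definitions.

- **(E1)** For $C=\emptyset$ and neutral switches, $B$ is a matrix $B_0$ that does not depend on $G$, $D$ or $y$.
- **(E2)** Adding a node $u$ to $C$, or removing it, changes $O(1+|N[u]\triangle D|)$ entries. They all lie in the two rows of $\zeta_u$ and $z_u$.
- **(E3)** Going from neutral switches to those of $x$ changes $O(|N[x]\triangle D|)$ entries.
- **(E4)** An edge update $(u,v)$ changes $O(1)$ entries, and none if $u\notin C$.

### 5.2 Clusters

Let $c$ be a sufficiently large constant, and set
$$p=\max\{1,\ell/4\},\qquad \theta=2\ell(5+\ln n),\qquad r=\theta(1+c\ln n)=\tilde O(\ell).$$
Divide the updates into *periods* of length $p$.

**Snapshots.** Each node $u$ has a *snapshot* $\sigma(u)$, initially $N[u]$. A counter records how many updates to its outgoing edges have happened since the snapshot was taken. At the end of each period, we take a node with the largest counter, breaking ties by index. We set $\sigma(u)=N[u]$ and reset its counter.

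Dietz and Sleator [DS87] show that if $n$ counters, initially zero, grow by a total of at most $p$ per round and the largest is then reset, no counter exceeds $p(2+\ln n)$. Therefore
$$|N[u]\triangle\sigma(u)|\le\ell(3+\ln n).\tag{4}$$
This holds even if we use the snapshots as they were up to $\ell/2$ updates ago.

**Centers.** We carve balls with random radii, as in [Bar96]. Every snapshot ever taken becomes a center, and centers are numbered $D_1,D_2,\dots$ in order of creation. There are at most $2n$ of them. Center $D_j$ receives two independent random values:

- a radius $\rho_j$, exponentially distributed with mean $\theta$;
- a node $y_j$, uniform in $V\setminus D_j$, or arbitrary if $D_j=V$.

We cap the radii at $c\theta\ln n$. W.h.p. this changes nothing, so we ignore the cap when computing probabilities.

Node $u$ belongs to the cluster $C_j$ for the smallest $j$ with $|\sigma(u)\triangle D_j|\le\rho_j$. Such a $j$ exists because $\sigma(u)$ is itself a center. Later centers do not affect this choice, so at most one node changes its cluster per period. By (4), every $u\in C_j$ satisfies $|N[u]\triangle D_j|\le r$.

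**Lemma 5.3.** *Fix the update sequence, a time, and a minimum cut $(L,S,R)$ at that time with $|L|<2\ell$. Consider the clusters at a fixed period boundary at most $\ell/2$ updates earlier. With probability at least $1/e$ over the radii, some cluster $C_j$ contains $L$. In that case $|N[L]\triangle D_j|\le r$.*

*Proof.* By Lemma 3.1 and (4), the snapshot of every $u\in L$ is within distance $\theta/2$ of $N[L]$. So these snapshots are within distance $\theta$ of each other. Snapshots and centers do not depend on the radii.

Let $d_j=\min_{u\in L}|\sigma(u)\triangle D_j|$, and condition on $j$ being the first index with $\rho_j\ge d_j$. The exponential distribution is memoryless, so $\rho_j\ge d_j+\theta$ with probability $1/e$. Then ball $j$ contains all snapshots of $L$, and no earlier ball contains any. Hence $L\subseteq C_j$. Finally, $|N[L]\triangle D_j|\le\theta/2+\rho_j\le r$. ∎

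**Bookkeeping.** We maintain all distances $|N[u]\triangle D_j|$ and $|N[u]\triangle N[u']|$. One matrix product initializes them. An edge update changes $O(n)$ of them by one each. The distances of a new center $N[u]$ are copied from the second table. So the clustering costs $\tilde O(n)$ per update.

For each node $u$, we also store $N[u]\triangle D_j$ for its own cluster, and its lists of non-neighbors in both directions. We keep these data and the cluster assignment in persistent balanced search trees. Earlier versions can then be read, counted and sampled with logarithmic overhead.

### 5.3 The Algorithm for One Scale (Proof of Theorem 5.1)

We use Theorem 4.1 with $s=4\ell$ and the matrix $B_0$ from (E1).

**Trunks.** We keep two kinds of trunks, both with neutral switches.

- Each center has a *cluster trunk*, with $C=C_j$, $D=D_j$ and $Z_0=\operatorname{diag}(\{u\in C_j:y_j\notin N[u]\})$.
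- There is one *global trunk*, with $C=D=V$ and $Z_0=0$. It handles graphs that are almost complete.

**Generations.** At time $0$ and at every period boundary, we start a new *generation* of probes. Its set-up refers to the graph and the clusters at its starting time.

1. Bring the trunks up to date. Create the trunk of the new center from $B_0$, apply the edge updates of the last period, and move the reassigned node. By (E1), (E2) and (E4), this takes $O(r)$ entry changes in total.
2. Sample $\lceil n/\ell\rceil$ nodes independently and uniformly.
3. For each sampled node $x$, with $x\in C_j$, fork the trunk of $C_j$ and set the switches for the probe $(C_j,x,y_j)$. By (E3), this takes $O(r)$ entry changes.
4. For each sampled node $x$ with $1\le|V\setminus N[x]|\le5r$, choose $y$ uniformly from $V\setminus N[x]$. If $|\{u:y\notin N[u]\}|\le5r$, fork the global trunk and set $Z_0$ and $Z_1$ for the probe $(V,x,y)$. This also takes $O(r)$ entry changes.

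The triples $(C,x,y)$ of a generation stay fixed. Each later edge update is applied to all of its forks, with $O(1)$ entry changes each by (E4). For each probe we also maintain $|W|$, $|N[x]|$ and whether it is valid.

To produce the list, we query the fork of every valid probe. Unless the answer is "dense", we list $L_0$ with its value, $x$, and $N[L_0]\setminus N[x]$.

**Update time.** A generation lives for at most two periods, so we create its forks with $t=\Theta(r)$. Each fork operation then costs $\tilde O(\ell\Phi/n)$. The set-up costs
$$\tilde O\Bigl(r\Phi+\frac n\ell\cdot r\cdot\frac{\ell\Phi}{n}\Bigr)=\tilde O(\ell\Phi).$$
Applying one edge update to all forks, or querying all forks, costs $\tilde O(\Phi)$.

For $\ell\ge4$, a generation spends its first period on the set-up and on catching up with the updates that arrive meanwhile. This needs $\tilde O(\Phi)$ work per update. It produces the lists during its second period. Its set-up ends before the next one begins, and later changes to the trunks do not affect its forks.

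For $\ell\le2$, we perform the entire set-up and produce the list immediately after each update. In both cases, the generation that answers started at most $\ell/2$ updates ago, and the worst-case update time is $\tilde O(\Phi)$.

**Preprocessing.** By (E2), the matrix of cluster $C_j$ differs from $B_0$ in at most $2|C_j|$ rows. Its nullity follows from the rank of a $|C_j|\times n$ matrix, and all these ranks cost $O(n^\omega)$ together. The global matrix differs from $B_0$ in at most $n$ rows and has nullity $n$.

Theorem 4.1 therefore builds all trunks in $\tilde O(n\Phi)$ time. We also set up the first generation now, so that it can answer from the start.

**Correctness.** The probes do not depend on the random field elements or on the sketch. So by Theorem 4.1, Lemma 5.2 and a union bound, all listed data are correct w.h.p. This proves part (1).

For part (2), fix the time and the cut $(L,S,R)$. Call a probe *good* if $x\in L\subseteq C$ and $y\in R$. A good probe is valid, and it has $L_0=L$ by Lemma 5.2. By Lemma 3.1,
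$$|\operatorname{supp}(B)|=|L|+|N[L]\setminus N[x]|<2|L|<4\ell,$$
so its fork does not answer "dense". It thus suffices to show that the answering generation has a good probe.

With probability at least $1-1/e$, this generation samples a node of $L$. Let $x$ be the first such node. There are two cases.

*Case 1: $|R|\ge2r$.* By Lemma 5.3, with probability at least $1/e$ some cluster $C_j$ contains $L$. Then $V\setminus D_j$ differs from $R=V\setminus N[L]$ in at most $r$ elements. So
$$\Pr[y_j\in R]\ge\frac{|R|-r}{|R|+r}\ge\frac13 .$$
The sample, the radii and the nodes $y_j$ are independent. Hence step 3 creates a good probe with probability at least $(1-1/e)/(3e)>0.077$.

*Case 2: $|R|<2r$.* By Lemma 3.1, every node currently has fewer than $2|R|$ non-neighbors in each direction. When the generation started, it had fewer than
$$2|R|+\ell/2\le\tfrac52|R|<5r .$$
So both upper bounds in step 4 held. At that time, $V\setminus N[x]$ contained at least $|R|-\ell/2\ge|R|/2$ nodes of $R$. Thus $y\in R$ with probability at least $1/5$. Hence step 4 creates a good probe with probability at least $(1-1/e)/5>0.12$.

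In both cases, after subtracting the polynomially small error probabilities, $L$ is listed with probability at least $1/15$. ∎

## 6 Open Problems

With current bounds on matrix multiplication, a gap remains between our exponent $1.58$ and the exponent of about $1.53$ for strong connectivity. It arises because each fork performs its own thin matrix products. Can these be combined into fewer, larger products?

Our reduction uses unit node weights in two places: the degree argument of Lemma 3.1, and the passage from cuts to ranks. We do not know how to extend it to polynomially large weights. It would also be interesting to remove the randomization.

## References

- [AHKR26] F. Adena, M. Henzinger, C. Kern, D. Rutschmann. Incremental exact vertex connectivity. arXiv:2610.21531.
- [AW14] A. Abboud, V. Vassilevska Williams. Popular conjectures imply strong lower bounds for dynamic problems. FOCS 2014.
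- [Bar96] Y. Bartal. Probabilistic approximation of metric spaces and its algorithmic applications. FOCS 1996.
- [BJMY25] J. Blikstad, Y. Jiang, S. Mukhopadhyay, S. Yingchareonthawornchai. Global vs. s-t vertex connectivity beyond sequential: almost-perfect reductions and near-optimal separations. STOC 2025.
- [BN19] J. van den Brand, D. Nanongkai. Dynamic approximate shortest paths and beyond: subquadratic and worst-case update time. FOCS 2019.
- [BNS19] J. van den Brand, D. Nanongkai, T. Saranurak. Dynamic matrix inverse: improved algorithms and matching conditional lower bounds. FOCS 2019.
- [Bra21] J. van den Brand. Unifying matrix data structures: simplifying and speeding up iterative algorithms. SOSA 2021.
- [CF14] G. Cormode, D. Firmani. A unifying framework for $\ell_0$-sampling algorithms. Distributed and Parallel Databases, 2014.
- [CKL+22] L. Chen, R. Kyng, Y. P. Liu, R. Peng, M. Probst Gutenberg, S. Sachdeva. Maximum flow and minimum-cost flow in almost-linear time. FOCS 2022.
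- [CMT26] J. Chuzhoy, R. Mosenzon, O. Trabelsi. Faster algorithms for global minimum vertex-cut in directed graphs. arXiv:2512.24355.
- [DS87] P. Dietz, D. Sleator. Two algorithms for maintaining order in a list. STOC 1987.
- [EGIN97] D. Eppstein, Z. Galil, G. Italiano, A. Nissenzweig. Sparsification: a technique for speeding up dynamic graph algorithms. J. ACM, 1997.
- [HLT01] J. Holm, K. de Lichtenberg, M. Thorup. Poly-logarithmic deterministic fully-dynamic algorithms for connectivity, minimum spanning tree, 2-edge, and biconnectivity. J. ACM, 2001.
- [IMH82] O. Ibarra, S. Moran, R. Hui. A generalization of the fast LUP matrix decomposition algorithm and applications. J. Algorithms, 1982.
- [JNSY25] Y. Jiang, C. Nalam, T. Saranurak, S. Yingchareonthawornchai. Deterministic vertex connectivity via common-neighborhood clustering and pseudorandomness. STOC 2025.
- [KK26] Y. Kenneth-Mordoch, R. Krauthgamer. Fully dynamic edge connectivity in $\tilde O(n^{12/13})$ time. arXiv:2607.10689.
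- [KMS22] A. Karczmarz, A. Mukherjee, P. Sankowski. Subquadratic dynamic path reporting in directed graphs against an adaptive adversary. STOC 2022.
- [LNP+21] J. Li, D. Nanongkai, D. Panigrahi, T. Saranurak, S. Yingchareonthawornchai. Vertex connectivity in poly-logarithmic max-flows. STOC 2021.
- [NI92] H. Nagamochi, T. Ibaraki. A linear-time algorithm for finding a sparse $k$-connected spanning subgraph of a $k$-connected graph. Algorithmica, 1992.
- [San04] P. Sankowski. Dynamic transitive closure via dynamic matrix inverse. FOCS 2004.
- [San07] P. Sankowski. Faster dynamic matchings and vertex connectivity. SODA 2007.
- [VXXZ24] V. Vassilevska Williams, Y. Xu, Z. Xu, R. Zhou. New bounds for matrix multiplication: from alpha to omega. SODA 2024.

## A Sparse Recovery

*Proof of Lemma 4.4.* Identify the marked indices with distinct field elements. Choose $\Theta(\log n)$ independent, uniformly random maps from these indices to $4s$ buckets, and store them explicitly. Also choose independent uniform $\lambda_i\in\mathbb F$. For each bucket of each map, the sketch contains
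$$\sum_i\lambda_iz_i\qquad\text{and}\qquad\sum_i i\,\lambda_iz_i,$$
summed over the indices in that bucket. Call a bucket *occupied* if it contains an index $i$ with $z_i\neq0$. W.h.p., the first sum is nonzero exactly for the occupied buckets.

If some map has more than $s$ occupied buckets, we report that there are more than $s$ nonzero positions. Otherwise, each occupied bucket proposes the quotient of its second sum by its first. We output the proposals that are marked indices and lie in an occupied bucket under every map.

Fix an index $i$. Call a map *bad for $i$* if the nonzero positions other than $i$ occupy at most $s$ buckets and $i$ lands in one of them. This has probability at most $1/4$. So w.h.p. every index has a map that is not bad for it.

Suppose that we output a list. Then under such a map, $i$ shares its bucket with no other nonzero position. If $z_i\ne0$, this bucket proposes $i$, and $i$ is accepted. If $z_i=0$, this bucket is unoccupied, and $i$ is rejected. ∎

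## B Bounding the Exponent

By [VXXZ24], $\omega(1,1,1.5)\le2.795$ and $\omega(1,1,2)\le3.2504$. The function $\omega(1,1,\cdot)$ is convex. For $\mu=0.5795$, we have $1/\mu<1.7257$, so
$$\omega(1,1,1/\mu)\le2.795+0.9108\cdot0.2257<3.0006 .$$
Since $\omega(1,\mu,\mu)=\mu\,\omega(1,1,1/\mu)$, both exponents in $\Phi$ are at most $1+1.0006\,\mu<1.5799$.

Using only square products, we have $\omega(1,\mu,\mu)\le1-\mu+\mu\omega$. The choice $\mu=1/(4-\omega)$ then gives $\Phi=O(n^{1+1/(4-\omega)})$. This exponent is below $2$ whenever $\omega<3$, and it equals $1.5$ if $\omega=2$.
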